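\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate]{leftmargin=2.2em,itemsep=3pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\boldsymbol 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\aff}{\mathrm{aff}}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Cov}{Cov}

\title{Optimal topological expanders of bounded degree}
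\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $d$-dimensional simplicial complex has topological overlap at least $c$ if, under every continuous map to $\R^d$, some point is covered by at least a $c$ fraction of its $d$-faces. Gromov asked whether large complexes of bounded degree can have overlap bounded away from zero. Kaufman, Kazhdan and Lubotzky (for $d=2$) and Evra and Kaufman (for all $d$) showed that they can, with very small constants. We prove that the best possible constant is
\[
 \frac{(d+1)!}{(d+1)^{d+1}},
\]
the value recently found by Norin for complete complexes. This is the topological counterpart of a theorem of Fox, Gromov, Lafforgue, Naor and Pach on affine maps.
\end{abstract}

\section{Introduction}

Let $X$ be a finite $d$-dimensional simplicial complex, and let $X(d)$ be the set of its $d$-faces. The \emph{degree} of $X$ is the largest number of $d$-faces through one vertex. For a continuous map $f:|X|\to\R^d$ write
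\[
 \ov(f)=\max_{y\in\R^d}\bigl|\{\sigma\in X(d):y\in f(\sigma)\}\bigr|,
 \qquad\text{and let}\qquad
 c^{\tp}(X)=\min_f\frac{\ov(f)}{|X(d)|}.
\]
Allowing only maps that are affine on each face gives a number $c^{\aff}(X)\ge c^{\tp}(X)$.

We ask how large these numbers can be when $X$ is sparse. Let $\beta_d^{\tp}$ be the supremum of all $c$ for which there are $d$-dimensional complexes $X_1,X_2,\ldots$ of uniformly bounded degree with $|X_i(d)|\to\infty$ and $c^{\tp}(X_i)\ge c$. Define $\beta_d^{\aff}$ in the same way, so that $\beta_d^{\tp}\le\beta_d^{\aff}$. Put
\[
 \theta_d=\frac{(d+1)!}{(d+1)^{d+1}}=e^{-(1+o(1))d}.
\]

\subsubsection*{Previous work}

For complete complexes, positive lower bounds on the overlap are due to Boros and F\"uredi~\cite{BF} and B\'ar\'any~\cite{Barany} in the affine case, and to Gromov~\cite{Gromov} in the continuous case. Bukh, Matou\v sek and Nivasch~\cite{BMN} gave the upper bound $\theta_d+o(1)$. Norin~\cite{Norin} has just proved that it is attained in both cases. Holmsen and Hubard~\cite{HH} treat dense complexes that need not be complete.

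Gromov~\cite{Gromov} asked whether $\beta_d^{\aff}$ and $\beta_d^{\tp}$ are positive. Fox, Gromov, Lafforgue, Naor and Pach~\cite{FGLNP} answered the affine question in its sharpest form: $\beta_d^{\aff}$ equals the limiting affine overlap of complete complexes. Their proof uses the semi-algebraic nature of the affine problem and does not apply to continuous maps.

The inequality $\beta_d^{\tp}>0$ was proved by Kaufman, Kazhdan and Lubotzky~\cite{KKL} for $d=2$ and by Evra and Kaufman~\cite{EK} for all $d$. Both papers use skeleta of Ramanujan complexes, together with the form of Gromov's criterion given by Dotterrer, Kaufman and Wagner~\cite{DKW}. Dikstein and Dinur~\cite{DD24} removed the dependence of the constants on the degree and on the ambient dimension, and obtained overlap $\exp(-d^{O(1)})$ for the natural weights on faces. All these bounds are derived from cofilling inequalities. Matou\v sek and Wagner~\cite{MW} showed that this route falls short of $\theta_3$ even for complete complexes. To our knowledge, $\beta_d^{\tp}$ was not known for any $d\ge2$.

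\subsubsection*{Our results}

We show that bounding the degree costs nothing asymptotically.

\begin{theorem}\label{thm:main}
For every $d\ge1$,
\[
 \beta_d^{\tp}=\beta_d^{\aff}=\frac{(d+1)!}{(d+1)^{d+1}}.
\]
\end{theorem}

The new assertion is $\beta_d^{\tp}\ge\theta_d$. From now on $d$ is fixed, $\theta=\theta_d$, and cochains have coefficients in $\F_2$.

The complexes come from \emph{admissible quotients} $Y$ of the affine building of $\mathrm{PGL}_n$ over a local field with residue field $\F_q$. These are defined in Section~\ref{sec:prelim}, and for the moment we need only the following facts. For fixed $n$ and $q$ there are arbitrarily large such $Y$. The vertices of $Y$ have $n$ types, and each maximal face, or \emph{chamber}, has one vertex of each type. The number $N_J$ of chambers containing a given face depends only on $n$, $q$ and the set $J$ of types of that face. Every vertex lies in the same number $Q$ of chambers.

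For $M\ge1$ let $[M]=\{1,\ldots,M\}$ and $W=V(Y)\times[M]$, and let $\Delta(W)$ be the full simplex on $W$. Choose a chamber of $Y$, then $d+1$ of its vertices, and then a label in $[M]$ for each of these vertices, all uniformly at random. For a family $G$ of $d$-faces of $\Delta(W)$, let $w(G)$ be the probability that the resulting face belongs to $G$.

\begin{theorem}\label{thm:building}
Let $\varepsilon>0$. Let $n$ be large in terms of $d$ and $\varepsilon$, let the prime power $q$ be large in terms of $d$, $\varepsilon$ and $n$, and let $Y$ be a sufficiently large admissible quotient. Then for every $M\ge1$ and every continuous $f:\Delta(W)\to\R^d$ there are a point $y\in\R^d$ and a $d$-cocycle $G$ of $\Delta(W)$ such that
\[
 w(G)\ge\theta-\varepsilon\qquad\text{and}\qquad y\in f(\sigma)\ \text{ for all }\sigma\in G.
\]
\end{theorem}

For $M=1$ this says that the $d$-skeleton of $Y$, with its natural weights, has almost optimal overlap. The labels serve only to remove the weights.

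\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:building}]
Let $0<\varepsilon<\theta/3$, and fix $n$ and $q$ as in Theorem~\ref{thm:building}. For a set $J$ of $d+1$ types put $r_J=N_J/Q\in(0,1]$. Call $P\subseteq[M]^J$ a \emph{parity set} if its indicator is a sum modulo $2$ of $d+1$ functions, each of which ignores one coordinate. There are at most $2^{(d+1)M^d}$ parity sets, and $[M]^J$ is one of them. Put each element of $[M]^J$ into $H_J$ independently with probability $r_J$. By Hoeffding's inequality, for large $M$ there is an outcome with
\begin{equation}\label{eq:sample}
 \bigl||H_J\cap P|-r_J|P|\bigr|\le\varepsilon r_JM^{d+1}\qquad\text{for every parity set }P.
\end{equation}
Fix $M$ and such sets $H_J$. They do not depend on $Y$.

Let $X$ be the complex generated by the faces $\{(v_j,h_j):j\in J\}$, where $(v_j)_{j\in J}$ is a $d$-face of $Y$ of type $J$ and $h\in H_J$. Its degree is bounded independently of $Y$. Given a continuous map $|X|\to\R^d$, extend it to $\Delta(W)$ and take $y$ and $G$ from Theorem~\ref{thm:building}.

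For a $d$-face $\sigma$ of $Y$, the cocycle $G$ is a coboundary on the simplex $\Delta(\sigma\times[M])$. Hence the labellings of $\sigma$ that belong to $G$ form a parity set. If $Y$ has $N$ chambers, then it has $N/N_J$ faces of type $J$, and $r_JN/N_J=N/Q$ does not depend on $J$. Summing~\eqref{eq:sample} over all $\sigma$ therefore gives
\[
 \frac{|G\cap X(d)|}{|X(d)|}\ge\frac{w(G)-\varepsilon}{1+\varepsilon}\ge\theta-3\varepsilon .
\]
Also $|X(d)|\to\infty$ as $Y$ grows. Thus $\beta_d^{\tp}\ge\theta$.

The bound $\beta_d^{\aff}\le\theta$ follows from~\cite{FGLNP} and~\cite{BMN}; we recall why. By~\cite[Theorem~1.3]{BMN} there are arbitrarily large finite sets $S\subset\R^d$ such that no point lies in more than $(\theta+o(1))\binom{|S|}{d+1}$ of the simplices spanned by $S$. Fix a large such $S$, and send the vertices of a complex $X$ independently to uniform points of $S$. For a given $y$, consider the event that a given $d$-face has two vertices with the same image or is sent to a simplex containing $y$. It has probability at most $\theta+\varepsilon$. If $X$ has bounded degree, the number of faces for which it occurs has variance $O(|X(d)|)$. As $y$ varies, only boundedly many different families of simplices arise. Chebyshev's inequality now gives $c^{\aff}(X)\le\theta+2\varepsilon$ when $|X(d)|$ is large.
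\end{proof}

\subsubsection*{Proof outline}

Every chamber of $Y$ is a large simplex, so Norin's theorem yields a heavily covered point for each chamber. These points may all be different, and we need a single one. We therefore use the idea behind that theorem rather than its statement. Norin attaches to a cocycle $G$ a polynomial $p_G$ on probability vectors. He shows by Morse theory that, in degrees at most $d$, the set $\{p_G<\theta\}$ has no homology relative to $\{p_G=0\}$.

As usual, $f$ is first replaced by a family of cochains indexed by the simplices of a triangulation of the target. Suppose that all the $d$-cocycles in this family have weight less than $\theta-\varepsilon$. For each of them, a moment estimate shows that the nearly uniform vectors on almost every chamber lie in $\{p_G<\theta\}$. We use Norin's result to change the family by a coboundary so that it \emph{vanishes} on all simplices inside these sublevel sets (Theorem~\ref{thm:local}). When tested on simplices made of nearly uniform vectors, the new cochains are not merely below a threshold: their density is smaller than any fixed power of $1/n$. At this point a lossy cofilling argument gives a contradiction.

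It remains to find enough such simplices to form an expander, while losing only factors polynomial in $n$. Passing through all the chambers of an apartment would cost $n!$, which is too much. Our main new construction (Theorem~\ref{thm:spread}) spans a simplex on any $d+2$ nearby chambers by adding their lattice chains with varying delays. This simplex is covered by polynomially many chambers, and it stays close to their barycenters. The complex $R$ formed by these simplices is an expander with polynomial constants (Theorem~\ref{thm:expansion}). We prove this by adapting known local-to-global arguments.

\subsubsection*{Organization}

Section~\ref{sec:prelim} collects background, including the results we quote from~\cite{Norin}. Section~\ref{sec:local} proves the localization theorem. Section~\ref{sec:spread} constructs the simplices and deduces Theorem~\ref{thm:building} from Theorem~\ref{thm:expansion}, which is proved in Section~\ref{sec:expansion}.

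\subsubsection*{AI disclosure}

The arguments and the text were produced by an AI model, Claude. They have not been formally verified.

\section{Preliminaries}\label{sec:prelim}

\subsubsection*{Cochains and weighted densities}

We identify a cochain with the set of faces on which it equals $1$, and write $\one$ for the $0$-cochain that equals $1$ on every vertex. Let $T$ be a complex of dimension at most $d$, and let $Z$ be any complex. A \emph{chain--cochain map} $a:C_*(T)\to C^{d-*}(Z)$ is a linear map that sends $i$-chains to $(d-i)$-cochains and satisfies $\delta a(\tau)=a(\partial\tau)$. Vertices of $T$ have zero boundary, so they are sent to cocycles.

We regard $\Delta(V)$ as the set of probability vectors on $V$. For a family $G$ of $d$-faces let
\[
 p_G(\mu)=(d+1)!\sum_{e\in G}\prod_{v\in e}\mu_v .
\]
This is the chance that $d+1$ independent draws from $\mu$ form a member of $G$. The set $\{p_G=0\}$ is the subcomplex of faces that contain no member of $G$. The following result is the source of the constant $\theta$.

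\begin{theorem}[{Norin~\cite[Theorem~4.1]{Norin}}]\label{thm:norin}
If $V$ is finite and $G$ is a $d$-cocycle of $\Delta(V)$, then
\[
 H_j(\{p_G<\theta\},\{p_G=0\};\F_2)=0\qquad(0\le j\le d).
\]
\end{theorem}

For an open cover $\cU$ of $\Delta(W)$ and $B\subseteq\Delta(W)$, let $S^{\cU}_*(B)$ be spanned by the singular simplices of $B$ that lie in one member of $\cU$.

\begin{lemma}[{\cite[Lemma~2.3]{Norin}}]\label{lem:small}
There are an open cover $\cU$ and a chain map $\mathsf r$ from the singular chains of $\Delta(W)$ to its simplicial chains with the following properties. For $A\subseteq B\subseteq\Delta(W)$, the pair $(S^{\cU}_*(B),S^{\cU}_*(A))$ has the same homology as $(B,A)$. The map $\mathsf r$ sends points to vertices, and it sends $S^{\cU}_*(|Z|)$ into $C_*(Z)$ for every subcomplex $Z$.
\end{lemma}

\subsubsection*{Buildings}

Let $n\ge3$, $\Bbbk=\F_q((\pi))$ and $\mathcal O=\F_q[[\pi]]$. A \emph{lattice} is a free $\mathcal O$-submodule of $\Bbbk^n$ of rank $n$. Its \emph{index} is defined by $\ind\mathcal O^n=0$ and by $\ind\Lambda-\ind\Lambda'=\dim_{\F_q}\Lambda/\Lambda'$ for $\Lambda'\subseteq\Lambda$. The vertices of the building $\cB$ are the classes $[\Lambda]=\{\pi^m\Lambda:m\in\Z\}$. The \emph{type} of $[\Lambda]$ is $\ind\Lambda$ modulo $n$. A \emph{chamber} is a chain of lattices $F=(F_a)_{a\in\Z}$ with
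\[
 F_a\subset F_{a+1},\qquad\ind F_a=a,\qquad F_{a+n}=\pi^{-1}F_a .
\]
Its vertices are $[F_0],\ldots,[F_{n-1}]$, and the faces of $\cB$ are the subsets of chambers. The link of $[\Lambda]$ is the complex of flags of proper nonzero subspaces of $\pi^{-1}\Lambda/\Lambda\cong\F_q^n$. The group $\GL^\circ$ of matrices with determinant in $\mathcal O^\times$ preserves indices and is transitive on chambers. Consequently the stabilizer of a face is transitive on the chambers containing that face.

An \emph{admissible quotient} is a finite quotient $Y=\Gamma\backslash\cB$, where $\Gamma$ is a group of automorphisms induced by elements of $\GL^\circ$, and every nontrivial element of $\Gamma$ moves every vertex by distance at least $4$ in the $1$-skeleton. Then $Y$ is a simplicial complex, and its nonempty faces have the same links as in $\cB$. Arbitrarily large admissible quotients exist. Indeed, the Cartwright--Steger group~\cite{CS} acts simply transitively on the vertices of $\cB$ and is residually finite, so we may take deep normal subgroups of finite index in it. The Ramanujan complexes of~\cite{LSV} arise in this way, but we do not need the Ramanujan property.

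\subsubsection*{Correlation and concentration}

For a face $x$ and a set $J$ of its types, $x_J$ denotes the subface of type $J$. A random face $x$ is \emph{$\lambda$-product} (compare~\cite{GLL}) if the following holds. Whenever $A,J,J'$ are disjoint sets of types, $g$ is a real function of $x_J$ and $h$ is a real function of $x_{J'}$,
\[
 |\Cov(g,h\mid x_A)|\le\lambda\,\E[g^2\mid x_A]^{1/2}\,\E[h^2\mid x_A]^{1/2}.
\]
The next two lemmas are weak forms of known results; see~\cite{DD19} and~\cite{DH}.

\begin{lemma}\label{lem:product}
If $q\ge4n^2$, a uniform chamber of an admissible quotient is $(2n^3/\sqrt q)$-product.
\end{lemma}

\begin{proof}
The one-dimensional links of $Y$ are complete bipartite graphs or incidence graphs of projective planes of order $q$. Their second normalized eigenvalue is at most $\ell=q^{-1/2}$. All links of positive dimension, including $Y$ itself, are connected. By Oppenheim's trickling down theorem~\cite{Opp}, the weighted $1$-skeleton of each of them has second eigenvalue at most $\lambda_0=\ell/(1-(n-2)\ell)\le2/\sqrt q$.

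Consider such a link with $r$ types. Let $g$ and $h$ have mean $0$ and variance $1$, and depend on two different single types. Testing the eigenvalue bound on $g\pm h$ gives $|\E gh|\le(r-1)\lambda_0$. So the required inequality holds for $|J|=|J'|=1$ with constant $n\lambda_0$.

For $J=J_1\sqcup J_2$ we have
\[
 \Cov(g,h)=\E\Cov(g,h\mid x_{J_1})+\Cov(\E[g\mid x_{J_1}],h),
\]
and similarly for $J'$, also after conditioning on $x_A$. Induction and the Cauchy--Schwarz inequality give the constant $|J||J'|n\lambda_0$ in general.
\end{proof}

\begin{lemma}\label{lem:moment}
Suppose that the uniform chamber $C$ of $Y$ is $\lambda$-product. Let $g:Y(d)\to[0,1]$, and let $\bar g(C)$ be the average of $g$ over the $d$-faces of $C$. For all integers $m\ge1$ and all $\gamma>0$,
\[
 \Pr\bigl[|\bar g-\E\bar g|\ge\gamma\bigr]\le\gamma^{-2m}\Bigl((2m)^{2m}\bigl((d+1)^2/n\bigr)^m+\lambda\Bigr).
\]
\end{lemma}

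\begin{proof}
Put $\xi_J=g(C_J)-\E g(C_J)$. The $2m$-th central moment of $\bar g$ is the average of $\E[\xi_{J_1}\cdots\xi_{J_{2m}}]$ over independent uniform sets $J_1,\ldots,J_{2m}$ of $d+1$ types. If some $J_i$ is disjoint from all the others, this expectation is at most $\lambda$. Otherwise it is at most $1$, and the intersection graph of the sets contains a forest with $m$ edges. There are at most $(2m)^{2m}$ such forests. Removing leaves one at a time shows that each occurs with probability at most $((d+1)^2/n)^m$. Now apply Markov's inequality.
\end{proof}

\section{Intersection cochains and localization}\label{sec:local}

\subsection{Intersection cochains}

We pass from maps to cochains by the construction of Dotterrer, Kaufman and Wagner~\cite{DKW}.

\begin{lemma}\label{lem:intersection}
Let $|W|>d$ and let $f:\Delta(W)\to\R^d$ be continuous. There are a finite $d$-dimensional complex $T$, a $d$-cycle $\zeta$ of $T$ and a chain--cochain map $a:C_*(T)\to C^{d-*}(\Delta(W))$ such that
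\begin{enumerate}[label=\textup{(\alph*)}]
\item $a(\zeta)=\one$;
\item for each vertex $v$ of $T$, some point lies in the $f$-images of all members of $a(v)$;
\item for each $\tau\in T$ of positive dimension, some set of at most $d^2$ vertices meets every member of $a(\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the map of~\cite[Lemma~3.1]{Norin}. It records mod-two intersection numbers with a piecewise linear approximation of $f$, and it satisfies~(a). The images of the members of $a(v)$ under the approximation all contain $v$. By compactness, we may take the approximation so close that every family of $d$-faces whose $f$-images have no common point keeps this property. This gives~(b). By the cited lemma, $a(\tau)$ has at most $d$ pairwise disjoint members when $\dim\tau\ge1$. Each has at most $d$ vertices, so the union of a maximal disjoint family gives~(c).
\end{proof}

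\subsection{Localization}

Fix $T$, $\zeta$ and $a$ as in Lemma~\ref{lem:intersection}, and fix the sets in~(c). As in~\cite[Section~4.2]{Norin}, for $\tau\in T$ let $S_\tau$ be the union of these sets over the faces of $\tau$ of positive dimension, and let $V_\tau=W\setminus S_\tau$. Then
\begin{equation}\label{eq:S}
 |S_\tau|\le2^{d+1}d^2 .
\end{equation}
For an edge $vv'$ of $\tau$, the cochain $a(v)+a(v')=\delta a(vv')$ vanishes on $\Delta(V_\tau)$. So the cocycles $a(v)$ with $v\in\tau$ have a common restriction $G_\tau$ to $\Delta(V_\tau)$. Put
\[
 B_\tau=\{\mu\in\Delta(V_\tau):p_{G_\tau}(\mu)<\theta\},\qquad I_\tau=\{\mu\in\Delta(V_\tau):p_{G_\tau}(\mu)=0\}.
\]
The cochain $a(\tau)$ vanishes on the subcomplex $I_\tau$. If $\eta$ is a face of $\tau$, then $B_\tau\subseteq B_\eta$ and $I_\tau\subseteq I_\eta$.

In~\cite{Norin}, enlarged versions of the sets $B_\tau$ have a common point, and this gives a contradiction directly. No such point is available to us. We use instead the following version of the argument, in which a whole complex replaces the point.

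\begin{theorem}\label{thm:local}
Let $R$ be a finite complex and let $\Psi:|R|\to\Delta(W)$ be continuous. There is a chain--cochain map $a':C_*(T)\to C^{d-*}(R)$ such that $a'(\zeta)=\one$, and $a'(\tau)(\sigma)=0$ whenever $\Psi(\sigma)\subseteq B_\tau$.
\end{theorem}

\begin{proof}
Take $\cU$ and $\mathsf r$ from Lemma~\ref{lem:small}, and put $\hat a(\tau)=a(\tau)\circ\mathsf r$. This singular cochain vanishes on $S^{\cU}_*(I_\tau)$. By induction on $i=\dim\tau$, we choose cochains $\hat b(\tau)$ of degree $d-i-1$ on $S^{\cU}_*(B_\tau)$ that vanish on $S^{\cU}_*(I_\tau)$ and satisfy
\begin{equation}\label{eq:primitive}
 \delta\hat b(\tau)=\hat a(\tau)+\hat b(\partial\tau)\qquad\text{on }S^{\cU}_*(B_\tau).
\end{equation}
Here cochains of degree $-1$ are zero.

By the nesting of the sets, the right side of~\eqref{eq:primitive} is defined on $S^{\cU}_*(B_\tau)$ and vanishes on $S^{\cU}_*(I_\tau)$. By induction, its coboundary is $\hat a(\partial\tau)+\hat a(\partial\tau)+\hat b(\partial\partial\tau)=0$. It is thus a relative cocycle of degree $d-i$. Over a field, cohomology is dual to homology, so Theorem~\ref{thm:norin} and Lemma~\ref{lem:small} provide $\hat b(\tau)$.

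Order the vertices of $R$, and regard each face $\sigma$ as a singular simplex by means of $\Psi$. A fixed, sufficiently large number of barycentric subdivisions gives a chain map $\psi:C_*(R)\to S^{\cU}_*(\Delta(W))$ with $\psi(\sigma)$ supported in $\Psi(\sigma)$. Let $b(\tau)(\sigma)=\hat b(\tau)(\psi\sigma)$ if $\Psi(\sigma)\subseteq B_\tau$, and let $b(\tau)(\sigma)=0$ otherwise. Define
\[
 a'(\tau)=\hat a(\tau)\circ\psi+\delta b(\tau)+b(\partial\tau).
\]
Then $\delta a'(\tau)=\hat a(\partial\tau)\circ\psi+\delta b(\partial\tau)=a'(\partial\tau)$.

If $\Psi(\sigma)\subseteq B_\tau$, then all faces of $\sigma$ are mapped into $B_\eta$ for all faces $\eta$ of $\tau$. Evaluating~\eqref{eq:primitive} on $\psi\sigma$ gives $a'(\tau)(\sigma)=0$. Finally, $b$ is zero on $d$-simplices and $\partial\zeta=0$. Hence $a'(\zeta)=a(\zeta)\circ\mathsf r\circ\psi=\one$.
\end{proof}

\section{Spread simplices and the overlap bound}\label{sec:spread}

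\subsection{The complex of chambers}\label{sec:R}

Put $D=\{0,\ldots,d+1\}$ and $n_1=(d+2)^2$, and assume $n>n_1$. Let $Y$ be an admissible quotient, and let $Y_D$ be the subcomplex of faces with all types in $D$.

We define a complex $R$. Its vertices are the pairs $(j,C)$, where $j\in D$ and $C$ is a chamber of $Y$. Such a vertex has \emph{type} $j$, and its \emph{base} is the vertex of $C$ of type $j$. A set of vertices of distinct types is a face of $R$ if their bases form a face of $Y$. In other words, $R$ is obtained from $Y_D$ by replacing each vertex with $Q$ nonadjacent copies. The same definition for $\cB$ gives a complex $\widetilde R$ on which $\GL^\circ$ acts, and $R=\Gamma\backslash\widetilde R$.

Let $R_J$ be the set of faces of type $J$, and let $x$ be a uniform maximal face of $R$. Then $x_J$ is uniform in $R_J$. The \emph{norm} of an $i$-cochain $z$ of $R$ is
\begin{equation}\label{eq:norm}
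 \|z\|=\sum_{J\subseteq D,\ |J|=i+1}\Pr[z(x_J)=1].
\end{equation}

\begin{theorem}\label{thm:expansion}
There is an integer $c=c(d)$ such that the following holds for all $n>n_1$ and all $q$ that are large in terms of $d$ and $n$. If a chain--cochain map $a':C_*(T)\to C^{d-*}(R)$ satisfies $\|a'(\tau)\|\le n^{-c}$ for all $\tau\in T$, then $a'(\zeta)=0$ for every $d$-cycle $\zeta$ of $T$.
\end{theorem}

We prove this in Section~\ref{sec:expansion}.

\subsection{Merging chambers}

We next map $R$ into $Y$ so that every point lands near the barycenter of a chamber. Points of $|Y|$ are viewed as probability vectors on $V(Y)$. Sums of lattices give a classical notion of convexity in $\cB$; see~\cite{JSY}. Complexes whose vertices are large faces also appear in agreement testing~\cite{BM,DDswap}.

\begin{theorem}\label{thm:spread}
There is an integer $c'=c'(d)$ with the following property. For $n>n_1$ there are a continuous map $\Phi:|R|\to|Y|$ and, for each nonempty $J\subseteq D$, at most $n^{c'}$ maps $E_\omega$ from $R_J$ to the set of chambers of $Y$, such that
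\begin{enumerate}[label=\textup{(\alph*)}]
\item each $E_\omega$ sends a uniform element of $R_J$ to a uniform chamber;
\item if $\sigma\in R_J$ and $\mu\in\Phi(\sigma)$, then $\mu$ is supported on one of the chambers $E_\omega(\sigma)$, and all its coordinates are at most $1/(n-n_1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We work in $\widetilde R$ and $\cB$. Let $\sigma=\{(j,F^j):j\in J\}$ be a face of $\widetilde R$. Its bases lie in a common chamber $F$, so $F^j_a=F_a$ whenever $a\equiv j\pmod n$. It follows that $F^j_a\subseteq F_{a+n}$ and $F_a\subseteq F^j_{a+n}$ for all $a$. Hence
\begin{equation}\label{eq:near}
 F^j_a\subseteq F^{j'}_{a+2n}\qquad(j,j'\in J,\ a\in\Z).
\end{equation}

For $j\in D$ and $a\in\Z$ choose $t_j(a)\in(a,a+\frac12)$ with $t_j(a+n)=t_j(a)+n$. Choose them so that $1$ and the numbers $t_j(a)$ with $0\le a<n$ are linearly independent over $\mathbb Q$. For fixed $j\ne j'$, the differences
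\begin{equation}\label{eq:diff}
 t_j(a)-t_{j'}(a')\qquad(0\le a<n,\ a'\in\Z)
\end{equation}
are then distinct, and they form finitely many cosets of $n\Z$. So there is $\gamma\in(0,\frac12)$ such that, for every pair $j\neq j'$, any two of them are more than $2\gamma$ apart.

Put $K=(d+2)(2n+2)$. Let $u=(u_j)_{j\in J}$ be the barycentric coordinates of a point of $\sigma$. We say that the \emph{event} $(j,a)$ occurs at time $t_j(a)-Ku_j$. For $s\in\R$ let $a_j(s)$ be the largest $a$ for which $(j,a)$ occurs at or before time $s$, and put
\[
 \Lambda_s=\sum_{j\in J}F^j_{a_j(s)} .
\]
These lattices increase with $s$, and $\Lambda_{s+n}=\pi^{-1}\Lambda_s$. For a lattice $\Lambda$ let $\ell(\Lambda,u)$ be the length of $\{s:\Lambda_s=\Lambda\}$. It depends only on $[\Lambda]$. It is continuous in $u$, being a finite sum of lengths of intersections of intervals whose endpoints are affine in $u$. Give $[\Lambda]$ the \emph{mass} $\min\{1,\ell(\Lambda,u)/\gamma\}$.

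\begin{claim}\label{cl:face}
If $u_j=0$, then the masses are the same as those defined by the face $\sigma\setminus\{(j,F^j)\}$.
\end{claim}

\begin{proof}
Some $j'$ has $u_{j'}\ge1/(d+2)$. Then $a_j(s)\le s$ and $a_{j'}(s)>s+Ku_{j'}-\frac32>s+2n$. By~\eqref{eq:near}, the $j$-th summand of $\Lambda_s$ is contained in the $j'$-th.
\end{proof}

Call $u$ \emph{generic} if no two events are simultaneous. The other points lie on the hyperplanes $K(u_j-u_{j'})=t_j(a)-t_{j'}(a')$. At most $(d+2)^2n(2K+2)$ of these meet the simplex, whose dimension is at most $d+1$. So they cut it into at most $n^{c'}$ regions $\omega$, for a suitable $c'=c'(d)$. The regions depend on $J$ but not otherwise on $\sigma$.

\begin{claim}\label{cl:chamber}
For generic $u$, the lattices $\Lambda_s$ form a chamber, which depends only on $\sigma$ and the region of $u$. All but at most $n_1$ of its vertices have mass $1$.
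\end{claim}

\begin{proof}
At each event the index of one summand grows by one, so the index of $\Lambda_s$ grows by at most one. Together with periodicity, this shows that the lattices form a chamber. The chamber is determined by the order of the events, which is constant on a region.

Suppose that a lattice of this chamber has $\ell(\Lambda,u)<\gamma$. It appears at some event $(j,a)$ and is replaced at some event $(j',a')$. After multiplying $\Lambda$ by a power of $\pi$, we may assume $0\le a<n$. Events with the same first coordinate are more than $\frac12$ apart, so $j\ne j'$. Moreover, the difference~\eqref{eq:diff} is within $\gamma$ of $K(u_j-u_{j'})$. By the choice of $\gamma$, each ordered pair $(j,j')$ allows at most one pair $(a,a')$. Different vertices appear at different events, so at most $n_1$ vertices have mass less than $1$.
\end{proof}

Let $E_\omega(\sigma)$ be the chamber of Claim~\ref{cl:chamber}. Generic points are dense. By continuity, on the closure of $\omega$ the masses are supported on $E_\omega(\sigma)$ and have sum at least $n-n_1$. Define $\Phi(u)$ by dividing the masses by their sum. By Claim~\ref{cl:face} this gives a continuous map $|\widetilde R|\to|\cB|$, and it satisfies~(b).

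The maps $\Phi$ and $E_\omega$ commute with $\GL^\circ$, so they descend to the quotients by $\Gamma$. Since $\GL^\circ$ is transitive on chambers, all fibers of $E_\omega$ over chambers of $\cB$ have the same cardinality. Since $\Gamma$ acts freely on chambers, the fiber over a chamber of $Y$ is in bijection with the fiber over any of its lifts. This proves~(a).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:building}}

Let $T$, $\zeta$ and $a$ be given by Lemma~\ref{lem:intersection} for $f$. By part~(b) of that lemma, it is enough to find a vertex $v$ of $T$ with $w(a(v))\ge\theta-\varepsilon$. Suppose that there is none.

Define $\Psi:|R|\to\Delta(W)$ by applying $\Phi$ and then sharing the mass of each vertex of $Y$ equally among its $M$ labelled copies. Let $a'$ be given by Theorem~\ref{thm:local}. We show that all the cochains $a'(\tau)$ have small norm.

Fix $\tau\in T$ and a vertex $v$ of $\tau$. For a $d$-face $e$ of $Y$ let $g(e)$ be the fraction of its $M^{d+1}$ labellings that belong to $a(v)$. In the notation of Lemma~\ref{lem:moment},
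\[
 \E\bar g=w(a(v))<\theta-\varepsilon .
\]
Call a chamber $C$ \emph{bad} if $C\times[M]$ meets $S_\tau$ or if $\bar g(C)>\theta-\varepsilon/2$.

Let $\sigma\in R_J$, and suppose that none of the chambers $E_\omega(\sigma)$ is bad. By Theorem~\ref{thm:spread}(b), each $\mu\in\Psi(\sigma)$ is supported on $C\times[M]$ for one of these chambers $C$. In particular $\mu\in\Delta(V_\tau)$. Also, $\mu$ gives mass at most $1/(n-n_1)$ to the copies of any one vertex of $Y$. We distinguish whether or not two of the $d+1$ draws from $\mu$ are copies of the same vertex, and obtain
\[
 p_{G_\tau}(\mu)\le\binom{d+1}2\frac1{n-n_1}+\Bigl(\frac n{n-n_1}\Bigr)^{d+1}\bar g(C)<\theta ,
\]
provided $n$ is large in terms of $d$ and $\varepsilon$. Thus $\Psi(\sigma)\subseteq B_\tau$, and so $a'(\tau)(\sigma)=0$.

By Theorem~\ref{thm:spread}(a) and the union bound, it follows that
\[
 \|a'(\tau)\|\le2^{d+2}n^{c'}\Pr[C\text{ is bad}],
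\]
where $C$ is a uniform chamber. A given vertex of $Y$ lies in $C$ with probability $n/|V(Y)|$. Take $m=c+c'+1$, which depends only on $d$. By~\eqref{eq:S} and Lemmas~\ref{lem:product} and~\ref{lem:moment},
\[
 \Pr[C\text{ is bad}]\le\Bigl(\frac{4m}\varepsilon\Bigr)^{2m}\frac{(d+1)^{2m}}{n^m}
 +\Bigl(\frac2\varepsilon\Bigr)^{2m}\frac{2n^3}{\sqrt q}+\frac{2^{d+1}d^2n}{|V(Y)|}.
\]
Choose first $n$, then $q$, and then $|V(Y)|$ so large that each of the three terms is at most $n^{-c-c'}/(3\cdot2^{d+2})$, and so that Theorem~\ref{thm:expansion} applies. These choices do not depend on $M$, $f$ or $\tau$.

We conclude that $\|a'(\tau)\|\le n^{-c}$ for every $\tau$. Theorem~\ref{thm:expansion} gives $a'(\zeta)=0$, whereas Theorem~\ref{thm:local} gives $a'(\zeta)=\one$. This contradiction completes the proof.\qed

\section{Expansion of the complex of chambers}\label{sec:expansion}

We now prove Theorem~\ref{thm:expansion}. The methods of this section are known. We give full proofs because we need constants that are polynomial in $n$ and independent of $q$.

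\subsection{Cones in the links}

The link of a face $\rho$ of $R$ carries the norm~\eqref{eq:norm}, with $x$ conditioned to contain $\rho$ and with $J$ avoiding the types of $\rho$. In links we also allow the empty face. Thus a $(-1)$-cochain is an element of $\F_2$, its norm is $0$ or $1$ accordingly, and its coboundary is the corresponding constant $0$-cochain.

The next proof uses the averaged cones of Gromov~\cite{Gromov}, in the form developed by Lubotzky, Meshulam and Mozes~\cite{LMM}. Short cones in these buildings were also constructed in~\cite{DD24}.

\begin{lemma}\label{lem:cone}
There is $L\ge1$, bounded by a power of $n$ that depends only on $d$, with the following property. Let $Z$ be the link of a nonempty face $\rho$ of $R$, and let $g$ be an $i$-cochain of $Z$ with $0\le i<\dim Z$. Then there is an $(i-1)$-cochain $h$ of $Z$ with
\[
 \|h\|\le L\|g\|\qquad\text{and}\qquad\|g+\delta h\|\le L\|\delta g\|.
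\]
\end{lemma}

\begin{proof}
Recall that a pure complex is \emph{Cohen--Macaulay} if the reduced homology of the complex and of each of its links vanishes below the top dimension. This property is inherited by links. It is also preserved by \emph{doubling} a vertex $v$, that is, by adding a new vertex with the same link as $v$. Indeed, doubling attaches a cone along the link of $v$, so the Mayer--Vietoris sequence gives the required vanishing for the whole complex. Each link of the new complex is an old link, possibly with $v$ doubled, so the same argument applies to links.

Let $Z_0$ be the link in $Y_D$ of the base of $\rho$. Then $Z$ consists of $Q$ copies of each vertex of $Z_0$. Single out one vertex in the base of $\rho$, and identify its link in $Y$ with the flag complex of $V=\F_q^n$. The rest of the base of $\rho$ is a flag $\rho_0$. The faces of $Z_0$ are the flags that are disjoint from $\rho_0$, form a flag together with $\rho_0$, and use dimensions from a prescribed set. Fix a complete flag $0=U_0\subset\cdots\subset U_n=V$ containing $\rho_0$. Also fix one copy in $Z$ of each vertex of $Z_0$.

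Let $\sigma$ be a possibly empty face of $Z$ with $\dim\sigma<\dim Z$. Then $|\sigma|\le d$. Let $\cL_\sigma$ be the lattice of subspaces generated by the $U_a$ and the base $\sigma_0$ of $\sigma$. Two chains in a modular lattice generate a distributive lattice~\cite[Chapter~III]{Birkhoff}. Hence every element of $\cL_\sigma$ has the form
\[
 \sum_{S\in\sigma_0\cup\{V\}}(S\cap U_{a_S}),
\]
and $|\cL_\sigma|\le(n+1)^{d+1}$. Since $\cL_\sigma$ contains a complete flag, it is graded by dimension. Every rank-selected subposet of a finite distributive lattice is shellable, and so has a Cohen--Macaulay order complex~\cite{Bjorner}. Passing to the link of $\rho_0$, we see that the subcomplex of $Z_0$ induced on $\cL_\sigma$ is Cohen--Macaulay of dimension $\dim Z$.

Let $Z_\sigma\subseteq Z$ be induced on the fixed copies of the vertices of this subcomplex, together with the vertices of $\sigma$. It arises by doubling some vertices, so its reduced homology vanishes below $\dim Z$. It contains $\sigma$, and it contains $Z_{\sigma'}$ for every $\sigma'\subseteq\sigma$. By induction on $|\sigma|$, starting with the empty face, we can therefore choose chains $k(\sigma)$ in $Z_\sigma$ with
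\[
 \partial k(\sigma)=\sigma+k(\partial\sigma).
\]
Each $k(\sigma)$ has at most $P=(2(n+1)^{d+1})^{d+1}$ faces.

The type-preserving automorphisms of $Z_0$ are transitive on its maximal faces. Combining them with permutations of copies shows that the same is true of $Z$. Let $\alpha$ be a uniform type-preserving automorphism of $Z$, and put $k_\alpha=\alpha k\alpha^{-1}$ and $h=g\circ k_\alpha$. Then
\[
 g+\delta h=(\delta g)\circ k_\alpha .
\]
For a uniform maximal face $x$ of $Z$, the face $\alpha^{-1}x$ is independent of $\alpha$. Given $\alpha^{-1}x$, each face of $k(\alpha^{-1}x_J)$ is sent by $\alpha$ to a uniform face of its own type. It follows that
\[
 \E\|h\|\le2^{d+2}P\|g\|,\qquad\E\|g+\delta h\|\le2^{d+2}P\|\delta g\|.
\]
By Markov's inequality, some $\alpha$ satisfies both required bounds with $L=3\cdot2^{d+2}P$.
\end{proof}

\subsection{From links to the whole complex}

Put $\kappa=2L(d+1)$ and $\eta=\frac12\kappa^{-(d+1)}$. The following lemma is a version of the local-to-global theorem of~\cite{KKL,EK}. The device that makes it independent of the degree is to perform only local corrections that gain a constant fraction; this comes from~\cite{DD24}.

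\begin{lemma}\label{lem:global}
Let $q$ be large in terms of $d$ and $n$, and let $z$ be an $i$-cocycle of $R$ with $0\le i\le d$ and $\|z\|\le\eta$. If $i=0$, then $z=0$. If $i\ge1$, then $z=\delta b$ for some $b$ with $\|b\|\le2L\|z\|$.
\end{lemma}

\begin{proof}
For a face $\rho$ with $|\rho|\le i+1$, define a cochain on its link by $z_\rho(\sigma)=z(\rho\cup\sigma)$. Suppose that $1\le|\rho|\le i$ and $\|z_\rho\|>2L\|\delta z_\rho\|$. Apply Lemma~\ref{lem:cone} to $z_\rho$ to get $h$. Let $b^\rho(\rho\cup\sigma)=h(\sigma)$, and let $b^\rho$ vanish on faces that do not contain $\rho$. Adding $\delta b^\rho$ to $z$ changes only faces containing $\rho$, and it replaces $z_\rho$ by $z_\rho+\delta h$. So $\|z\|$ decreases strictly, by at least
\[
 \tfrac12\Pr[\rho\subseteq x]\,\|z_\rho\|\ge\frac{\|b^\rho\|}{2L}.
\]
Repeat this as long as possible. The process ends, and the cochains $b^\rho$ used have total norm at most $2L$ times the initial norm of $z$. It is therefore enough to prove that the final cocycle, again called $z$, is zero. It satisfies
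\begin{equation}\label{eq:terminal}
 \|z_\rho\|\le2L\|\delta z_\rho\|\qquad(1\le|\rho|\le i+1).
\end{equation}
For $|\rho|=i+1$ this holds automatically, because the link of $\rho$ has a vertex and $\delta z_\rho$ is the constant $z(\rho)$.

Consider triples $(A,j,J)$ with $j\in A\subseteq D$, $|A|\le i+1$, $J\subseteq D\setminus A$ and $|J|=i+2-|A|$. Their number $N$ is bounded in terms of $d$. For such a triple put $A'=A\setminus\{j\}$ and
\[
 \xi_{A,j,J}=\Pr[z(x_{A'\cup J})=1\mid x_A]-\Pr[z(x_{A'\cup J})=1\mid x_{A'}].
\]
The random face $x$ is $\lambda$-product with $\lambda=2n^3/\sqrt q$. Indeed, its base is distributed as the part of type $D$ of a uniform chamber, and the copies are chosen independently given the base, so Lemma~\ref{lem:product} applies after averaging over the copies.

Condition on $x_{A'}$. Then $\xi=\xi_{A,j,J}$ is a function of $x_j$ with mean zero, and the indicator $g$ of $z(x_{A'\cup J})=1$ is a function of $x_J$. Moreover
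\[
 \E[\xi^2\mid x_{A'}]=\Cov(\xi,g\mid x_{A'})\le\lambda\,\E[\xi^2\mid x_{A'}]^{1/2}\,\E[g\mid x_{A'}]^{1/2}.
\]
Hence $\E\xi^2\le\lambda^2\E g\le\lambda^2\|z\|$. The sum $S$ of $|\xi_{A,j,J}|$ over all triples thus satisfies
\begin{equation}\label{eq:second}
 \E S^2\le N^2\lambda^2\|z\|.
\end{equation}

Since $\delta z=0$, we have $(\delta z_\rho)(\sigma)=\sum_{v\in\rho}z((\rho\setminus\{v\})\cup\sigma)$. For $\rho=x_A$ this gives
\[
 \|\delta z_{x_A}\|\le\sum_{j\in A}\|z_{x_{A\setminus\{j\}}}\|+S .
\]
Let $m_r=\max_{|A|=r}\|z_{x_A}\|$, a function of $x$. Then $m_0=\|z\|\le\eta$, and~\eqref{eq:terminal} gives $m_r\le\kappa(m_{r-1}+S)$ for $1\le r\le i+1$. Consequently
\[
 m_{i+1}\le\tfrac12+(d+1)\kappa^{d+1}S .
\]
Now $m_{i+1}=1$ whenever $z$ is nonzero on some face of $x$, and in that case $S\ge\eta/(d+1)$. By~\eqref{eq:second},
\[
 \|z\|\le2^{d+2}\Pr[m_{i+1}=1]\le2^{d+2}(d+1)^2\eta^{-2}N^2\lambda^2\|z\|.
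\]
The number $\eta$ does not depend on $q$. For large $q$ the coefficient on the right is less than $1$, so $z=0$.
\end{proof}

The last step is Gromov's cofilling argument~\cite{Gromov,DKW}.

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
Since $L$ is at most a power of $n$, we can choose $c=c(d)$ with $(1+\kappa)^dn^{-c}\le\eta$. By induction on $i=\dim\tau$, we construct cochains $b(\tau)$ of $R$ of degree $d-i-1$, zero for $i=d$, such that
\[
 \delta b(\tau)=a'(\tau)+b(\partial\tau),\qquad\|b(\tau)\|\le2L(1+\kappa)^in^{-c}.
\]
By induction, $z=a'(\tau)+b(\partial\tau)$ is a cocycle. For $i=0$ its norm is at most $n^{-c}$. For $i\ge1$, the simplex $\tau$ has at most $d+1$ facets, so
\[
 \|z\|\le n^{-c}+\kappa(1+\kappa)^{i-1}n^{-c}\le(1+\kappa)^in^{-c}\le\eta .
\]
Lemma~\ref{lem:global} provides $b(\tau)$ for $i<d$, and it gives $z=0$ for $i=d$. Thus $a'(\tau)=b(\partial\tau)$ for every $d$-simplex $\tau$, and $a'(\zeta)=b(\partial\zeta)=0$.
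\end{proof}

\section{Concluding remarks}

\subsubsection*{The degree.}

For fixed $d$ and $\varepsilon$, the only random objects in the construction are the sets $H_J$. They have bounded size and can be found by exhaustive search. With the quotients of~\cite{LSV}, the complexes are therefore explicit. Their degree, however, is very large. For $d=1$, Ramanujan graphs of degree $O(\varepsilon^{-2})$ already have overlap at least $\frac12-\varepsilon$.

\begin{question}
For fixed $d\ge2$, are there arbitrarily large complexes with topological overlap at least $\theta_d-\varepsilon$ and degree polynomial in $1/\varepsilon$?
\end{question}

\subsubsection*{Top-dimensional faces.}

The proof needs $n$ to be much larger than $d$, since it relies on concentration inside a chamber. It says nothing about the chambers of a $d$-dimensional quotient, that is, about the case $n=d+1$.

\begin{question}
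Does the topological overlap of large $d$-dimensional Ramanujan complexes tend to $\theta_d$ as $q\to\infty$?
\end{question}

\end{document}
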